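\documentclass[prl,aps,twocolumn]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}
\title{Uniqueness of the critical field in planar athermal phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that criticality requires tuning in the standard model of an athermal transition, the driven zero-temperature random field Ising model, on the square lattice. At every disorder strength the connectivity length is infinite at exactly one value of the driving field. At all other values avalanches are exponentially cut off, and the non-Gaussian component of the noise falls at least as fast as the inverse area. The singular point is never a global instability: the hysteresis loop is continuous, and no avalanche covers a finite fraction of a large sample. This settles the planar case of an open problem and excludes the macroscopic jump inferred from simulations at weak disorder.
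\end{abstract}

\maketitle

For the planar Ising model in equilibrium, an arbitrarily weak random field removes the first order transition \cite{aw} and leaves a finite correlation length \cite{dx}. Athermal transitions are far less understood, because they follow metastable states to which comparisons of energy do not apply. Their standard model is the zero-temperature random field Ising model (RFIM) in a slowly rising field \cite{sethna}. One long-standing question is whether athermal criticality is tuned \cite{perkovic} or self-organized \cite{reche}. Another is whether a planar system has a global instability, that is, an avalanche of macroscopic size. Simulations have placed its onset at a disorder of $0.75$ \cite{vives} or $0.54$ \cite{spas} times the coupling, while scaling arguments and other simulations favor zero \cite{drossel,hayden}. The model is solved on trees \cite{dhar}. On the square lattice, Ding, Yang and Zhuang \cite{dyz} proved that at weak disorder most spins flip near one field. They left open whether a global avalanche occurs, except at strong disorder, where it does not.

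Chandni {\it et al.} \cite{chandni} approached these questions through the non-Gaussian component (NGC) of the resistivity noise of NiTi films. They found sharp peaks at the transformation temperatures. Using a picture of independent boxes of size $\xi$, they read each peak as a tuned divergence of $\xi$ and a global instability. Higher order spectra have also been calculated in mean field theory \cite{mehta}. Here we prove, for the square lattice RFIM at every disorder strength, that (i) exactly one singular field exists, (ii) there is no global avalanche, even at that field, and (iii) the NGC gives a quantitative lower bound on $\xi$.

The idea is as follows. A jump requires a field at which transformed droplets cannot grow, while untransformed droplets cannot survive. If the former cannot grow, long pinned domain walls must exist. In the plane, two walls can be joined at the cost of one strongly pinning site. A bounded number of such sites therefore closes a wall of any size into a loop, and the untransformed droplet inside does survive.

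The spins $s_x=\pm1$, $x\in\mathbb Z^2$, are all down at $H=-\infty$. A spin flips up, or transforms, as soon as $J\sum_{y\sim x}s_y+h_x+H\ge0$, with $J>0$. The $h_x$ are independent with a common continuous and everywhere positive density, for example a Gaussian of any width. At a given $H$, let the threshold $r_x\in\{0,\dots,4\}$ be the number of transformed neighbors that $x$ needs, with $r_x=5$ if four are not enough. Nuclei ($r_x=0$) have positive probability, and so do pinning sites ($r_x=5$). We denote the latter probability by $q$.

Write $\Lambda_n=[-n,n]^2$ and measure diameters in the maximum norm. Paths, circuits and clusters use nearest neighbor steps, and the prefix $*$ allows diagonal steps too. Positive constants $c,C$ may change from line to line.

Let $A_U^-$ and $A_U^+$ be the sets that transform in a finite region $U$ when the outside is held down or up. They do not depend on the order of flips, and they shrink when thresholds are raised. On $U$, the state of any sample containing $U$ lies between them. The state of the plane is $A=\bigcup_nA^-_{\Lambda_n}$, with transformed fraction $m(H)=P(0\in A)$. Following the flips one at a time gives three facts.

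(a) A cluster of $A_U^-$ that lies in $V$ is contained in $A_V^-$.

(b) If each $x\in B\subset U$ has fewer than $r_x$ neighbors outside $B$, then $B$ is disjoint from $A_U^+$.

(c) Each site of $A_U^+\setminus A_U^-$ is joined to the boundary of $U$ by a path in that set.

Let $\pi_n^+$ be the probability that a path in $A^+_{\Lambda_n}$ joins the origin to the boundary of $\Lambda_n$. Let $\pi_n^-$ be the same for a $*$-path in $\Lambda_n\setminus A^-_{\Lambda_n}$. With $\pi_n=\min(\pi_n^+,\pi_n^-)$, the connectivity length is $\xi(H)=\sup_{n\ge1}n/|\ln\pi_n|$. By (c), it limits the range over which a spin can be influenced:
\begin{equation}
\phi_n\equiv P(0\in A^+_{\Lambda_n}\setminus A^-_{\Lambda_n})\le\pi_n\le e^{-n/\xi}. \label{phi}
\end{equation}

{\it Theorem.} There is a field $H_c$ with the following properties.

(i) $\xi(H)<\infty$ for all $H\ne H_c$. At $H_c$ one has $\pi_n\ge c/n$, so $\xi=\infty$. For small $\delta=|H-H_c|$, $\xi\ge c/(\delta|\ln\delta|)$.

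(ii) At every field, including $H_c$, $\phi_n\to0$ and $m$ is continuous. On an $N\times N$ torus, the largest avalanche of the whole sweep has size $o(N^2)$ in probability. For fixed $\delta>0$, the largest one with $|H-H_c|\ge\delta$ has size $O(\ln N)$ with probability tending to one.

(iii) Let $T(H)$ count the transformed spins of the torus, and let $Z=\sum_i\alpha_iT(H_i)$, with finitely many distinct $H_i\ne H_c$ and the $\alpha_i$ not all zero. The cumulants of $Z$ obey
\begin{equation}
\frac{|\kappa_4(Z)|}{\kappa_2(Z)^2}\le \frac{C\,[1+\max_i\xi(H_i)]^6}{N^2}. \label{ngc}
\end{equation}
For given $\alpha_i$, the constant is uniform over bounded $H_i$ whose spacings are bounded below.

We use four known tools. The first is the Harris inequality \cite{grimmett}: events that all increase, or all decrease, with the thresholds are positively correlated. Consequently, if a union of boundedly many such events has probability tending to one, so does the likeliest of them.

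The second is the Peierls estimate. Suppose each point of a square grid is bad with probability at most $\epsilon$, and points more than $k$ spacings apart depend on disjoint sets of thresholds. Then a given point lies in a $*$-connected set of $s$ bad points with probability at most $(C\epsilon^{1/(k+1)^2})^s$.

The third is the crossing theorem of K\"ohler-Schindler and Tassion \cite{kst}. For every positively correlated bond percolation with the symmetries of $\mathbb Z^2$, the probabilities of crossing a $2n\times20n$ rectangle the long and the short way satisfy
\begin{equation}
P_{\rm long}\ge\psi(P_{\rm short}), \label{rsw}
\end{equation}
where $\psi$ is a universal increasing homeomorphism of $[0,1]$. This covers a random set of sites, on opening the bonds between them. Applied to the complementary set, it also covers $*$-crossings, with another $\psi$.

The fourth is the influence theorem \cite{bkkkl}. The influence of a variable on an event is the probability that the other variables leave the event undecided. For an event of probability $p$ depending on $n$ independent identically distributed variables, some influence is at least $c\min(p,1-p)(\ln n)/n$.

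The main step concerns two conditions at a fixed field. Each is required for every integer $k\ge1$.

(S$^+$) The probability that $A^-_{\Lambda_{kL}}$ has a cluster of diameter at least $L$ tends to zero as $L\to\infty$.

(S$^-$) The probability that $\Lambda_{kL}\setminus A^+_{\Lambda_{kL}}$ has a $*$-cluster of diameter at least $L$ tends to zero as $L\to\infty$.

{\it Proposition.} (S$^+$) and (S$^-$) cannot both hold.

We assume (S$^+$) until the Proposition is proved. Each edge of a directed walk on the dual lattice passes between a left site and a right site. Call the walk a {\it wall in} $U$ if every left site $x$ lies in $U$ and has fewer than $r_x$ neighbors that either belong to $A_U^-$ or face $x$ across an edge having $x$ on its left. Thus the left sites hold even when the right sites transform. In particular, no left site is in $A_U^-$.

A wall remains a wall if we take a piece of it, erase loops, raise thresholds, or shrink $U$ around it. Lattice symmetries map walls to walls, provided that reflections also reverse the direction. An {\it $L$-wall at} $z$ is a self-avoiding wall in $z+\Lambda_{3L}$, of diameter $L$, that starts in $z+\Lambda_L$.

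{\it Lemma 1.} There is an absolute constant $\epsilon_0>0$ such that, for every $L$, an $L$-wall at the origin exists with probability at least $\epsilon_0$.

{\it Proof.} Suppose this fails for some $L$. Call $z\in L\mathbb Z^2$ bad if there is an $L$-wall at $z$. Let $G$ be the event that, for every $s\ge1$, no $*$-connected set of $s$ bad points lies within distance $(s+1)L$ of the origin. The Peierls estimate gives $P(G)\ge1/2$ if $\epsilon_0$ is small. By the Harris inequality, with positive probability $G$ holds and all sites of $\Lambda_L$ are nuclei.

On this event, suppose the cluster of the origin in $A^-_{\Lambda_n}$ lies in $\Lambda_{n-5L}$. Its outer boundary, run clockwise, is a simple cycle around $\Lambda_L$ and a wall in $\Lambda_n$. Each of its vertices starts an $L$-wall at the nearest grid point, contradicting $G$. Hence the cluster has diameter at least $n-5L$ with a probability bounded below in $n$. This contradicts (S$^+$). $\square$

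To force walls to intersect, we need them to be elongated. Adapting a counting idea of Bollob\'as and Riordan \cite{br}, we show that a wall with no elongated pieces would be too long to fit in the lattice. Let $u_j$ be the unit vector at angle $\pi/8+j\pi/4$. The width $w_j$ of a walk is the range of $u_j\cdot x$ along it. Put $K=10^6$ and $\eta=10^{-7}$.

{\it Lemma 2.} Let a walk have sufficiently large diameter $D$, and let all its initial pieces satisfy $|w_i-w_j|\le\eta D$ for all $i,j$. Then it contains $K$ consecutive pieces of diameter at least $D/20$.

{\it Proof.} As the initial piece grows, $w_0$ rises from $0$ to at least $0.9D$ in steps of at most $1$. After it passes $D/2$, we can cut $K$ consecutive pieces during each of which it grows by more than $2\eta D$. Every width then grows during every piece.

Fix one piece, of Euclidean diameter $\rho$, and put the origin on it. Consider the walk up to the end of this piece, with widths $w_j$. Each $u_j\cdot x$ attains its maximum or minimum on the piece. So there are signs $\sigma_j$, with $\sigma_{j+4}=-\sigma_j$, for which $g_j=\sigma_ju_j\cdot x$ satisfies
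\[
g_j\ge-\rho,\qquad \max g_j\ge w_j-\rho,\qquad |g_j|\le w_j .
\]
Choose $j$ with $\sigma_{j-1}=-\sigma_j$. The identity $u_{j-1}+u_{j+1}=\sqrt2u_j$ becomes $\sqrt2g_j+g_{j-1}=\pm g_{j+1}$. At the maximum of $g_j$ this gives
\[
(1+\sqrt2)\rho\ge\sqrt2w_j-w_{j+1}\ge0.2D .
\]
The piece has diameter at least $\rho/\sqrt2>D/20$. $\square$

Let $e_L$ be the probability that some wall in $\Lambda_{3L}$, contained in $\Lambda_{2L}$, has two widths that differ by more than $\eta L/4$.

{\it Lemma 3.} $\limsup_{L\to\infty}e_L>0$.

{\it Proof.} Let $Q_L(M)$ be the probability of an $L$-wall at the origin with at most $M$ edges, and let $L$ be a large multiple of $100$. Such a wall has two pieces of diameter $L/4$ at distance at least $L/2$. Outside an event of probability $e_L$, Lemma 2 applies to both. Each then contains an $(L/100)$-wall with at most $M/K$ edges, at a point of the grid $(L/100)\mathbb Z^2$. The two points can be chosen in boundedly many ways, and their boxes are disjoint. Therefore
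\begin{equation}
Q_L(M)\le e_L+C\,Q_{L/100}(M/K)^2 .
\end{equation}
Suppose $e_L\to0$. Choose $\epsilon<\epsilon_0/2$ with $4C\epsilon\le1$, and a large $L_0$ beyond which $e_L\le\epsilon$. Since $Q_{L_0}(1)=0$, induction gives $Q_L(K^n)\le2\epsilon$ for $L=100^nL_0$. For large $n$, $K^n=10^{6n}$ exceeds the number $16\cdot10^{4n}L_0^2$ of dual vertices in $\Lambda_{2L}$. The restriction on length is then void, which contradicts Lemma 1. $\square$

From now on $L$ runs through a subsequence on which a fixed pair satisfies $w_i-w_j>\eta L/4$ with probability bounded below. Use the oblique coordinates $a=u_i\cdot x$ and $b=\pm u_j\cdot x$, with the sign that preserves orientation. An $l\times t$ rectangle in these coordinates has length $l$ along a specified one of the directions $\pm a,\pm b$. It is {\it barred} if a wall crosses it in that direction.

Round the extreme coordinates of an elongated wall to a grid of mesh $\eta L/40$, inwards in $a$ and outwards in $b$. There are boundedly many outcomes. Hence some rectangle with $t\ge cL$, $l-t\ge cL$ and $l\le CL$ is barred with probability at least $c$. The half turn reverses its direction. A quarter turn or a lattice reflection exchanges $\pm u_i$ with $\pm u_j$. With translations, and a bounded change of $l$ and $t$, the bound thus holds for all four directions and all positions.

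Fix $U=\Lambda_{kL}$, with $k$ large enough that $U$ contains the boxes $z+\Lambda_{3L}$ of the boundedly many rectangles used below. By (S$^+$) and (a), with probability tending to one, $A_U^-$ and $A^-_{z+\Lambda_{3L}}$ agree on $z+\Lambda_{2L+1}$. Each of our $l\times t$ rectangles is therefore barred by a wall in $U$ with probability at least some $p>0$ independent of $L$. All walls below are walls in $U$.

We next select a wall in a way that survives the insertion of pinning sites. Let $[a_0,a_1]\times[b_0,b_1]$ be barred in the direction $+a$; the other directions are treated alike. Let $\Sigma$ be the set of sites with $a_0<a<a_1$. Start from $A_U^-$, transform all sites of $\Sigma$ with $b<b_0$, and let only the sites of $\Sigma$ with $b_0\le b\le b_1+1$ respond. Call the final set $F$. Let $I$ be the part of $F\cap\Sigma$ connected within that set to $b<b_0$.

The barring wall splits $\Sigma$ into an upper and a lower part. No upper site flips, since the first to do so would violate either the wall condition or the stability of $A_U^-$. The left sites are not in $A_U^-$, so $I$ lies in the lower part.

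Consider the dual edges with $I$ on the right and $\Sigma\setminus I$ on the left. Equally many enter and leave each vertex with $a_0+1<a<a_1-1$. Their net number across a path from the bottom to the top of $\Sigma$ is one. They therefore contain a self-avoiding walk from $a\le a_0+1$ to $a\ge a_1-1$, within $b_0-2\le b\le b_1+2$. It is a wall, because its left sites were free to flip and did not. The first such walk in a fixed ordering is the {\it lowest wall}. It depends only on $F$, and so has the following property.

(d) Setting $r_x=5$ at a site $x\notin A_U^-$ does not change $A_U^-$. Nor does it change the lowest wall, if $x$ is one of its left sites or is not among the sites allowed to respond.

Say that two edges {\it touch} if they share a vertex or a left site. To join two touching walls, take an initial piece of the first and a final piece of the second, such that the last edge of one touches the first edge of the other. Choose them with the least total length, so that no other pair of their edges touches. If these two edges have the same left site $x$, connect them by going counterclockwise around $x$. Otherwise switch walls at the common vertex. Every left site other than $x$ belongs to only one piece. The result is therefore a wall once we set $r_x=5$.

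The cost of this change is controlled as in other gluing arguments \cite{dst}. Suppose each configuration of an event $E$ is sent into $E'$ by setting at most $j$ thresholds to $5$, at sites that can be identified from the new configuration. The preimages of a configuration then have at most $q^{-j}$ times its probability, so
\begin{equation}
P(E')\ge q^jP(E). \label{cost}
\end{equation}

{\it Lemma 4.} Let $l\ge t+40$. A $(2l-t-30)\times(t+30)$ rectangle is barred with probability at least $qp^4/3$, if the $l\times t$ rectangles that meet it are barred with probability at least $p$.

{\it Proof.} Center the long rectangle at the origin, with direction $+a$, and put $d=t/2$. By the Harris inequality, with probability at least $p^4$ both
\begin{gather*}
[d+10-l,\,d+10]\times[-d,d],\\
[-d-10,\,l-d-10]\times[-d,d]
\end{gather*}
are barred in the direction $+a$, and $[-d,d]\times[-d-10,d+10]$ is barred both upwards and downwards. Call the lowest walls $\gamma_1,\gamma_2,\gamma_\uparrow,\gamma_\downarrow$.

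Trim $\gamma_1$ to a single crossing of the strip $d+12-l\le a\le d+8$, and $\gamma_2$ to a single crossing of the mirror image strip. Let $\tau_1$ be the final part of $\gamma_1$, and $\tau_2$ the initial part of $\gamma_2$, that crosses the column $|a|\le d+8$. There are three cases.

In the first, $\gamma_1$ and $\gamma_2$ touch. Joining them bars the long rectangle. The site $x$, if needed, is determined by the two walls and is a left site of both. By (d) it can be identified afterwards, so (\ref{cost}) applies with $j=1$.

In the second, they do not touch and $\tau_1$ is below $\tau_2$. Consider all self-avoiding walls that make a single crossing of the strip of $\gamma_2$ in the direction $+a$ within $|b|\le d+2$, do not touch $\gamma_1$, and have $\tau_1$ on their right. This family contains $\gamma_2$, because $\tau_1$ enters that strip below the start of $\gamma_2$ and never meets it. Let $\gamma$ be the first member in a fixed ordering.

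The wall $\gamma_\uparrow$ meets $\tau_1$ and ends on the left of $\gamma$. Follow it from its first vertex on $\tau_1$ until it first reaches $\gamma$, and continue along $\gamma$. The left sites of the first part lie on the right of $\gamma$, so none is a left site of $\gamma$. The combined walk is thus a wall without any change of thresholds.

Joining $\gamma_1$ to this wall bars the long rectangle. Since $\gamma$ does not touch $\gamma_1$, the site $x$, if needed, is a left site of both $\gamma_1$ and $\gamma_\uparrow$. Setting $r_x=5$ changes neither of them, by (d). It does not change the family either, because a walk that does not touch $\gamma_1$ cannot have $x$ as a left site. Hence $\gamma$ is unchanged, $x$ can be identified, and (\ref{cost}) applies again.

In the third case, they do not touch and $\tau_2$ is below $\tau_1$. We reflect the preceding argument in $a=0$ and reverse all directions, using $\gamma_2$ and $\gamma_\downarrow$ in place of $\gamma_1$ and $\gamma_\uparrow$. One of the three cases has probability at least $p^4/3$. $\square$

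We can now close the loop. Each use of Lemma 4 replaces $l-t$ by $2(l-t)-60$. After boundedly many steps we have $l\ge8t$, with a probability $p'>0$ independent of $L$. Take $[-4t,4t]\times[-3t,-2t]$, directed along $+a$, and its three images under iteration of $(a,b)\mapsto(-b,a)$. All four are barred with probability at least $p'^4$.

Cut each of the four lowest walls where it first reaches the midline of its rectangle. The second part of each crosses the first part of the next, near their common corner. We can thus choose one piece of each wall so that, cyclically, the last edge of each piece touches the first edge of the next. Take the choice of least total length and connect the pieces as before. The resulting closed walk winds once counterclockwise around $|a|,|b|\le t$. It becomes a wall after at most four thresholds are set to $5$. Each changed site is a left site of two lowest walls and is far from the other two rectangles. By (d) and (\ref{cost}), such a closed wall exists with probability at least $(qp')^4$.

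Let $\Omega$ be the set of sites around which this wall has positive winding number. If $x\in\Omega$ has a neighbor $y\notin\Omega$, the wall passes between them with $x$ on its left. The wall condition and the stability of $A_U^-$ then show that $B=\Omega\setminus A_U^-$ satisfies (b). Every path from $|a|,|b|\le t$ to infinity leaves $\Omega$ through a left site, and that site is in $B$. By planar duality, $B$ contains a $*$-circuit of diameter at least $t\ge cL$. So (S$^-$) fails, and the Proposition is proved.

The passage to a single critical field follows a scheme familiar from planar percolation \cite{br}. Define
\[
X_R^+=\{x:x\in A^-_{x+\Lambda_R}\},\quad X_R^-=\{x:x\notin A^+_{x+\Lambda_R}\}.
\]
These sites are respectively transformed and untransformed whatever happens beyond distance $R$. Both sets are positively correlated and have the symmetries of the lattice in law.

{\it Lemma 5.} Suppose (S$^+$) fails at $H$. Along a sequence $R\to\infty$, the probability that $X_R^+$ contains a circuit around the origin in $\Lambda_{3R}\setminus\Lambda_{2R}$ is bounded below at $H$, and tends to one at each $H'>H$. The same holds for (S$^-$), $X_R^-$, $*$-circuits and $H'<H$.

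{\it Proof.} Take $k$ and a sequence of $L$ along which the probability in (S$^+$) is bounded below. Put $R=2kL$, so that $A^-_{\Lambda_{kL}}\subset X_R^+$. Define $X_R^+$ by the same rule on a torus of side $10R$, and let $E$ be the event that it contains a path of diameter $L$. Then $P(E)\ge c$ at $H$.

For $0\le j\le4$, the derivative of $P(r_x\le j)$ is bounded below on $[H,H']$. Since $E$ is monotone, $dP(E)/dH$ is at least $c$ times the sum of the influences. All influences are equal, and hence
\[
dP(E)/dH\ge c\min[P(E),1-P(E)]\ln R .
\]
Thus $P(E)\to1$ at $H'$.

On $E$, one of boundedly many $2n\times20n$ lattice rectangles, with $n=\lfloor L/8\rfloor$, is crossed the short way. So $P_{\rm short}$, which is the same in the plane as on the torus, is bounded below at $H$ and tends to one at $H'$. By (\ref{rsw}) the same is true of $P_{\rm long}$. Boundedly many long crossings form the circuit, and the Harris inequality finishes the argument. The proof for $X_R^-$ is identical. $\square$

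To prove (i), let (S$^+$) fail at $H$ and let $H'>H$. Call $z\in R\mathbb Z^2$ bad if the circuit of Lemma 5, translated to $z$, is missing at $H'$. If a $*$-cluster of the complement of $X_R^+$ has diameter above $6R$, all grid points within distance $R$ of it are bad. For a suitable large $R$, the Peierls estimate shows that the sizes of these clusters have an exponential tail. Hence at $H'$ the probability $\pi_n^-$ decays exponentially, (S$^-$) holds, and by duality $A$ has an infinite cluster.

Likewise, below any field where (S$^-$) fails, transformed clusters have an exponential tail. There $\pi_n^+$ decays exponentially, (S$^+$) holds, and an infinite untransformed $*$-cluster exists.

The fields where (S$^+$) fails form an upper half line, which is nonempty because nuclei percolate at large $H$. Those where (S$^-$) fails form a lower half line, which is nonempty because pinning sites percolate at very negative $H$. By the Proposition the two half lines cover the axis, and we have just seen that they share at most one point. Their common endpoint is $H_c$. Since also $\pi_n\le1-q$, we obtain $\xi<\infty$ for $H\ne H_c$.

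For the divergence, let $Y_n$ be the event that a path in $A^+_{\Lambda_{4n}}$ joins $\Lambda_n$ to the boundary of $\Lambda_{3n}$. Such a path passes through one of the $16n$ boundary sites of $\Lambda_{2n}$, so $P(Y_n)\le16n\pi_n^+$. Suppose that at $H_c$ some $P(Y_n)$ were below a sufficiently small absolute constant $\epsilon_1$. By continuity this would persist slightly above $H_c$. The Peierls estimate would then make all clusters of $A$ finite, which is false. Hence $P(Y_n)\ge\epsilon_1$ at $H_c$ for all $n$.

Next we use the estimate of Ref.~\cite{ccfs}. The logarithmic derivative with respect to $H$ of the weight of a configuration in $\Lambda_{4n}$ is a sum of $O(n^2)$ independent, centered, bounded terms. The Cauchy--Schwarz inequality gives $|dP(Y_n)/dH|\le Cn$ near $H_c$. So $\pi_n^+\ge c/n$ whenever $n|H-H_c|\le c$. The same argument, with the phases exchanged, applies to $\pi_n^-$. Taking $H=H_c$, or $n$ of order $1/\delta$, completes (i).

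To prove (ii), fix any $H$. By the Proposition and Lemma 5, one of the two kinds of circuit has probability bounded below along a sequence of $R$. Its existence depends only on $\Lambda_{4R}\setminus\Lambda_R$. Along a sparse subsequence these events are independent, so almost surely one of them occurs. For $n\ge4R$ the sets $A^\pm_{\Lambda_n}$ agree on the circuit, and by (c) they agree at the origin. Hence $\phi_n\to0$.

It follows that $m$ is both the increasing limit of the continuous functions $P(0\in A^-_{\Lambda_n})$ and the decreasing limit of the continuous functions $P(0\in A^+_{\Lambda_n})$. It is therefore continuous.

On the torus, the transformed set lies between $X_R^+$ and the complement of $X_R^-$. The law of large numbers, followed by $R\to\infty$, gives $T(H)/N^2\to m(H)$ in probability. These functions are monotone and $m$ runs continuously from $0$ to $1$, so the convergence is uniform in $H$. The largest jump of $T$ is thus $o(N^2)$.

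Almost surely each avalanche has one trigger and is connected. If it occurs at $H\le H_c-\delta$, it lies in a transformed cluster at $H_c-\delta$. If it occurs at $H\ge H_c+\delta$, it lies in an untransformed cluster at $H_c+\delta/2$. The Peierls estimate above holds on the torus as well, and a union bound over sites gives the bound $O(\ln N)$.

Finally we turn to the NGC. Let $\xi=\max_i\xi(H_i)$, and expand $\kappa_4(Z)$ in joint cumulants of four spins. Four sites of diameter $D$ split into two groups at distance at least $D/3$. Replace each spin by its value in $A^-_{x+\Lambda_n}$, with $n=\lfloor D/7\rfloor$. For $D>0$ the groups become independent and the joint cumulant vanishes. By (\ref{phi}), the replacement changes it by at most $Ce^{-n/\xi}$. There are at most $CN^2(1+D)^5$ quadruples of diameter $D$, so
\[
|\kappa_4(Z)|\le CN^2(1+\xi)^6 .
\]
For the variance, take $cN^2$ sites at mutual distance at least $3$. Call one isolated if its four neighbors are pinning sites at the largest $H_i$, which has probability $q^4$ at that field. An isolated spin affects no other spin. It contributes $\sum_i\alpha_i\mathbf 1\{h_x+H_i\ge4J\}$ to $Z$, with variance $v>0$. Conditioning on all other random fields gives $\kappa_2(Z)\ge cvq^4N^2$. This proves (\ref{ngc}) and the Theorem.

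Equation (\ref{ngc}) is a rigorous form of the box picture of Ref.~\cite{chandni}. Any linear filter of a sampled sweep has the form of $Z$, and the same estimate bounds the mixed fourth cumulants that make up the non-Gaussian part of the second spectrum. An NGC of order one requires $\xi\ge cN^{1/3}$, and in a large sample this is possible only near $H_c$. A diverging $\xi$ and a global instability are, however, distinct phenomena: in this model the first always occurs and the second never does.

The results have definite limits. They concern the transformed fraction of a strictly planar model with short range coupling, and do not cover resistivity, elastic interactions or three dimensions. The length $\xi$ bounds the extent of avalanches from above. We have not decided whether avalanches themselves become scale free at $H_c$, or only the domains do. The estimate $o(N^2)$ also comes without a rate. At weak disorder nuclei are extremely rare, so a sample of accessible size may still switch in one event.

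In conclusion, the driven RFIM on the square lattice has exactly one singular field at every disorder strength, which rules out criticality over a range of fields. Its hysteresis loop has no jump, so the critical disorder for a macroscopic avalanche is zero. This answers the question of Ref.~\cite{dyz} in two dimensions and extends the rounding of first order transitions by disorder to athermal dynamics.

\end{document}
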